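\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Gapped clustered polynomials and unitary vertex algebras]{Connections between gapped clustered polynomials and unitary vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

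\begin{document}

\begin{abstract}
We study polynomials that factorize when $k$ variables cluster and that are the densest zero modes of a short-range Hamiltonian in the lowest Landau level. We prove that a uniform spectral gap forces a conformal structure on them. The rescaled particle operators at the edge of the droplet converge, for the physical inner product, to the generators of a unitary vertex superalgebra. The polynomials are correlation functions of this algebra, and they determine all of its correlation functions by an explicit formula. No conformal field theory is assumed. This establishes the bulk--edge correspondence of Moore, Read and Wen for clustered Hamiltonians. We deduce restrictions on the filling factor and the shift, and a characterization of the Read--Rezayi states.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A \emph{clustered polynomial} belongs to a sequence $\Psi_N$ of symmetric or antisymmetric polynomials that reproduces itself when $k$ variables meet: as they tend to $z$, the leading term of $\Psi_{N+k}$ is $\prod_i(x_i-z)^K\,\Psi_N$. The wave functions of Laughlin \cite{Laughlin}, Moore--Read \cite{MR} and Read--Rezayi \cite{RR} are clustered. So are the highest weight Jack polynomials of Bernevig and Haldane \cite{BH}, whose factorizations were studied in \cite{BGS} and by Colmenarejo, Dunkl and Luque \cite{CDL}. These polynomials are meant to model the fractional quantum Hall effect. For this one wants $\Psi_N$ to be the densest zero mode of a short-range Hamiltonian with a spectral gap.

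Three things have long been expected in that situation \cite{MR,Wen,Read}. The polynomials should be correlation functions of a chiral conformal field theory. The same theory should describe the edge of the droplet, including its quantum-mechanical inner product. Finally, the theory should be unitary. This \emph{bulk--edge correspondence} has rested on field-theoretic arguments or on an assumed screening property.

We prove the three statements from the gap (Theorem \ref{main}). We do not start from a conformal field theory. We construct one, in the form of a unitary vertex superalgebra with M\"obius symmetry, as the scaling limit of the edge. The gap makes the particle operators local on the space of zero modes. Locality and the minimality of the degree of $\Psi_N$ then bound all edge correlation functions and make their limits M\"obius covariant. The clustering property shows that the limit is nonzero, and then identifies it.

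\vspace{0.3cm}

Here is the plan. Section \ref{sec:op} introduces the operators. In Section \ref{sec:cl} we discuss earlier work, define clustered Hamiltonians and state the main theorem. Section \ref{sec:est} contains the estimates on zero modes, and Section \ref{sec:edge} constructs the edge fields. In Section \ref{sec:fact} we use the factorization at a cluster to complete the proof. Section \ref{sec:app} gives applications, among others to Jack polynomials, and Section \ref{sec:conc} lists what remains open.

\section{Polynomials and operators}\label{sec:op}

\subsection{Polynomial representations}
Fix $\varepsilon=1$ for bosons or $\varepsilon=-1$ for fermions. We write $dx$ for Lebesgue measure on $\mathbb C$ divided by $\pi$. Let $\cH_N$ be the Hilbert space of entire functions of $x_1,\dots,x_N$, symmetric for bosons and antisymmetric for fermions, with
\[
\|\Phi\|^2=\frac1{N!}\int|\Phi|^2\prod_ie^{-|x_i|^2}dx_i .
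\]
Operators act on the left. The annihilation operator $a_m$ sends $\Phi$ to $\sqrt{m!}$ times its coefficient of $x_1^m$. All brackets are graded commutators, so that $[a_m,a_n^\dagger]=\delta_{mn}$.

The magnetic translation $U_z$ acts in each variable by $\varphi(x)\mapsto e^{\bar zx-|z|^2/2}\varphi(x-z)$. A \emph{local operator} is a polynomial $O$ in the $a_m$ and $a_m^\dagger$, and we set $O(z)=U_zOU_z^{-1}$. Writing $a(z)=a_0(z)$, we have
\[
a(z)\Phi=e^{-|z|^2/2}\Phi(z,\cdot),\qquad a_1(z)\Phi=e^{-|z|^2/2}(\partial_z-\bar z)\Phi(z,\cdot).
\]
The bracket $[a_m(x),a_n(y)^\dagger]$ is a scalar of size $O(e^{-|x-y|^2/4})$.

For a unit vector $\Phi$ we write $\la O\ra=\la\Phi,O\Phi\ra$, and $\rho(x)=\|a(x)\Phi\|^2$ for the density. To a function $g$ we attach the operator
\[
T_g=\int g(x)\,a(x)^\dagger a(x)\,dx,
\]
which is the compression to $\cH_N$ of multiplication by $\sum_ig(x_i)$. In particular $T_{x^n}$ is the power sum $p_n$, and $T_{\bar x}=\sum_i\partial_i$.

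\subsection{Local Hamiltonians}
\begin{defi}
A \emph{local Hamiltonian} is an operator
\[
H=\sum_{B\in\mathcal B}\int B(x)^\dagger B(x)\,dx,
\]
where $\mathcal B$ is a finite set of polynomials in the $a_m$, each of which removes a fixed number of particles and lowers the degree by a fixed amount. Its kernel $\cZ=\bigoplus_N\cZ_N$ is the space of \emph{zero modes}, and $P$ is the orthogonal projection onto $\cZ$. We call $H$ \emph{gapped} if, for some $\gamma>0$, we have $H\ge\gamma(1-P)$ on every $\cH_N$.
\end{defi}

If $B$ annihilates a translation invariant polynomial $v$ in $n$ variables, the integral is a multiple of the sum, over all $n$-tuples of particles, of the projection onto the relative state $v$. Thus every finite sum of many-body pseudopotentials with positive coefficients is local.

The operator $H$ is bounded on $\cH_N$ and preserves the degree. A vector is a zero mode exactly when all the $B(x)$ annihilate it. Hence $\cZ$ is stable under the $a_m$ and the $U_z$, and a zero mode is also a zero mode as a function of any subset of its variables. Taking adjoints gives $Pa_m^\dagger(1-P)=0$, so the operators $Pa_m^\dagger$ have vanishing brackets with each other.

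\subsection{Unitary vertex algebras}
We follow \cite{Kac}. Let $V$ be a vertex superalgebra with vacuum $\one$, graded by an operator $L_0$, and generated by two fields $e(\zeta)=\sum e_n\zeta^{-n-h}$ and $f(\zeta)=\sum f_n\zeta^{-n-h}$ of weight $h$. We call $V$ \emph{unitary} if it has a positive definite Hermitian form with the following properties: $\|\one\|=1$; $e_n^\dagger=f_{-n}$; and the translation operator $L_{-1}$, the operator $L_0$ and $L_1=L_{-1}^\dagger$ satisfy the relations of $\mathfrak{sl}_2$. This is the usual notion \cite{CKLW}, except that we ask for M\"obius symmetry instead of a conformal vector and do not require the weight spaces to be finite dimensional.

We write $\la X_1(\zeta_1)\cdots X_p(\zeta_p)\ra$ for vacuum expectations in $V$. They are expansions of rational functions, which do not depend on the order of the fields except for the signs of parity. Their expansions along the diagonals are given by the operator products.

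\section{Clustered Hamiltonians}\label{sec:cl}

\subsection{The importance of the clustering property}
Haldane \cite{Haldane} observed that Laughlin's polynomial is the densest zero mode of a pseudopotential. Moore and Read \cite{MR} proposed to obtain further wave functions as correlation functions, and the algebraic side of this proposal is well developed. Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} related Jack polynomials at negative parameter to vertex algebras, and Estienne and Santachiara \cite{ES} connected them with $W$-algebras. Wen and Wang \cite{WW} axiomatized clustering by patterns of zeros, which \cite{LWWW,TW} study by means of vertex algebras. Our Definition \ref{def:cl} is close to their conditions.

The gap concerns the norms of these polynomials, which the algebraic theory does not control. Wen \cite{Wen} predicted the correlation functions at the edge. Dubail, Read and Rezayi \cite{DRR} derived the agreement of the physical and conformal inner products from a screening hypothesis. The closest work to ours is that of Read \cite{Read}. He argues that a gap makes the effective theory of the edge local, that a local chiral theory is conformal, and that this theory must be unitary and obey the spin--statistics relation. The outline of our argument is his. Our contribution is to construct the theory from the polynomials, prove convergence, and identify the limit.

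The gap hypothesis was recently verified for Laughlin's state at filling $1/3$ \cite{OpenAI,SK}. We use this only in Corollary \ref{cor:laughlin}.

\subsection{The main theorem}
\begin{defi}\label{def:cl}
A local Hamiltonian is \emph{clustered}, with positive integer parameters $k$ and $K$, if the following conditions hold.
\begin{enumerate}[(a)]
\item For each $N\geq0$, the space $\cZ_N$ is nonzero, and its elements of lowest degree $d_N$ form a line $\mathbb C\Psi_N$.
\item With suitable normalizations, for $Y=(y_1,\dots,y_k)$ and $X=(x_1,\dots,x_N)$,
\[
\Psi_{N+k}(Y,X)=\Psi_k(Y)\prod_ix_i^K\,\Psi_N(X)+\text{terms of higher degree in }Y.
\]
\item We have $2d_k=k(d_k-d_{k-1})$, and the integer $\cS=K-2d_k/k$ is positive.
\end{enumerate}
The \emph{filling factor} is $\nu=k/K$ and the \emph{shift} is $\cS$. We put $\sigma=1/\nu$ and $h=\cS/2$.
\end{defi}

The equality in (c) says that $\Psi_k$ is rotation invariant on the sphere. It holds whenever $\Psi_k$ is a power of the Vandermonde determinant. Examples are given in Section \ref{sec:jack}.

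By minimality of the degree, $\sum_i\partial_i\Psi_N=0$. So every $\Psi_N$ is translation invariant, that is, of highest weight in the sense of \cite{CDL}. Condition (b) gives
\begin{equation}\label{eq:d}
d_{N+k}=d_N+d_k+KN .
\end{equation}
When $k\mid N$, put $\Lambda_N=\sigma N-\cS$. Then
\[
d_N-d_{N-1}=\Lambda_N,\qquad d_{N+1}-d_N=\Lambda_N+\cS,\qquad 2d_N=N\Lambda_N .
\]
Thus $\Psi_N$ has degree at most $\Lambda_N$ in each variable. The polynomials with this degree bound form a finite-dimensional $SL_2$-module, in which $\Psi_N$ is an extremal vector of weight zero. It is therefore invariant, and
\begin{equation}\label{eq:inv}
\prod_ix_i^{\Lambda_N}\,\Psi_N(1/x_1,\dots,1/x_N)=\pm\Psi_N\qquad(k\mid N).
\end{equation}
Since $\Psi_N(0,\cdot)\neq0$, the degree in each variable is exactly $\Lambda_N$.

For a zero mode $\Phi$ we define the \emph{fusion} $[z]_n$ of $n$ variables by
\[
\Phi(z+t\xi_1,\dots,z+t\xi_n,X)=t^{d_n}\Psi_n(\xi)\,\Phi([z]_n,X)+O(t^{d_n+1}).
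\]
With this notation, (b) becomes
\begin{equation}\label{eq:cluster}
\Psi_{N+k}([z]_k,X)=\prod_i(x_i-z)^K\,\Psi_N(X).
\end{equation}
Finally, let $\Omega_N=\Psi_N/\|\Psi_N\|$, and let $\alpha_N=\|a_{\Lambda_N}\Omega_N\|^2$ be the occupation number of the last orbital.

\begin{thm}\label{main}
Let $H$ be clustered and gapped, and let $N\to\infty$ through multiples of $k$. There is a unitary vertex superalgebra $V$, generated by two fields $e$ and $f$ of weight $h$ which are even for bosons and odd for fermions, with the following properties.
\begin{enumerate}[(i)]
\item \emph{The edge converges to $V$.} We have $\alpha_N\asymp N^{(1-\cS)/2}$. Given a word $w$ in the $e_n$ and $f_n$, define $w_N$ by the substitutions
\[
e_n\mapsto\alpha_N^{-1/2}a_{\Lambda_N+h+n},\qquad f_{-n}\mapsto\alpha_N^{-1/2}Pa^\dagger_{\Lambda_N+h+n}.
\]
Then $\la\Omega_N,w_N\Omega_N\ra\to\la\one,w\one\ra$.
\item \emph{The ground states are correlation functions of $V$.} For each multiple $n$ of $k$ there is $v_n\in V$ such that $\Psi_n(x)=\la v_n,e(x_1)\cdots e(x_n)\one\ra$.
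\item \emph{The ground states determine $V$.} The function $G_j=\la f(y_1)\cdots f(y_j)e(x_1)\cdots e(x_j)\ra$ is
\[
G_j=c_j\,\frac{\Psi_{jk}([y_1]_{k-1},\dots,[y_j]_{k-1},x_1,\dots,x_j)}{\prod_{a<b}(y_a-y_b)^{(k-2)K}\prod_{a,i}(y_a-x_i)^K}.
\]
The constants $c_j\ne0$ are fixed by $G_0=1$ and by the condition that the leading term of $G_j$ at $y_j=x_1$ is $(y_j-x_1)^{-\cS}G_{j-1}$, in the remaining variables.
\item \emph{$V$ contains the charge current.} There is a field $J(\zeta)=\sum J_n\zeta^{-n-1}$ of $V$ with $J_n^\dagger=J_{-n}$ and
\[
[J_n,J_m]=n\nu\,\delta_{n+m,0},\quad[J_n,e(\zeta)]=-\zeta^ne(\zeta),\quad[J_n,f(\zeta)]=\zeta^nf(\zeta).
\]
\end{enumerate}
\end{thm}

When all the $f_n$ stand on the left of $w$, the projections in $w_N$ can be dropped. So (i) and (iii) give the asymptotics of every reduced density matrix of $\Psi_N$ at the edge. The formula in (iii) is the one obtained in the Moore--Read construction, when $\Psi_N$ is built from a simple current of order $k$. If the resulting functions $G_j$ violate positivity, the theorem excludes a gap.

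\section{Estimates on zero modes}\label{sec:est}
In Sections \ref{sec:est}--\ref{sec:fact}, $H$ is clustered and gapped. The letters $C$ and $c$ denote positive constants that do not depend on $N$, on the zero mode, or on positions.

\subsection{Density bounds}
Part (b) below is an incompressibility estimate. For Laughlin states, estimates of this kind were proved in \cite{LRY}.

\begin{lem}\label{lem:dens}
Let $\Phi\in\cZ_N$ be a unit vector.
\begin{enumerate}[(a)]
\item For every local operator $O$, we have $\|O(x)\Phi\|\le C_O$. In particular $\rho$ and $\nabla\rho$ are bounded.
\item For $\tau\ge1$ and $y\in\mathbb C$, we have $\tau^{-1}\int e^{-|x-y|^2/\tau}\rho(x)\,dx\le\nu+C/\tau$.
\item Let $k\mid N$, $R=\sqrt{\sigma N}$ and $L_0=\deg-d_N$. If $\deg\Phi\le d_N+\ell$, then $\rho(x)\le Ce^{-(|x|-R')^2}$ for $|x|\ge R'=\sqrt{R^2+\ell}$. For any $\Phi$ and $|x|>R$,
\[
\rho(x)\le Ce^{-(|x|-R)^2/4}+\frac{C\la L_0\ra}{|x|(|x|-R)} .
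\]
\end{enumerate}
\end{lem}

\begin{proof}
Any $n$ exponents of a monomial of $\Phi$ add up to at least $d_n$, and $d_n\ge\sigma n^2/2-Cn$ by \eqref{eq:d}. Hence the exponents $m_i$ satisfy
\begin{equation}\label{eq:pauli}
\sum_i(t-m_i)_+\le\max_n(nt-d_n)\le\nu t^2/2+Ct\qquad(t\ge1).
\end{equation}
The number of particles in any fixed finite set of orbitals is therefore bounded. This gives (a) for $x=0$, and the general case follows by translation.

For (b) we may take $y=0$. Put $q=\tau/(\tau+1)$. For $g=e^{-|x|^2/\tau}$, the operator $T_g$ multiplies a monomial by $\sum_iq^{m_i+1}$. Now insert \eqref{eq:pauli} into the identity $q^{m+1}=(1-q)^2\sum_{t\ge1}q^t(t-m)_+$.

In (c), $\Phi(x,\cdot)$ is a polynomial in $x$ of degree at most $\Lambda_N+\ell\le R'^2$. On $|x|=R'$ its norm is at most $Ce^{R'^2/2}$, by (a). The maximum principle bounds it outside by $C(|x|/R')^{R'^2}e^{R'^2/2}$, which gives the first estimate. For the second, choose $\ell$ so that $R'=(|x|+R)/2$. Apply the first estimate to the part of $\Phi$ on which $L_0\le\ell$. Apply (a) to the rest, whose squared norm is at most $\la L_0\ra/\ell$.
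\end{proof}

\subsection{Locality}
The next result is related to the exponential clustering theorem \cite{HK}. Since the bosonic operators are unbounded, we use Davies' weighted semigroup method \cite{Davies} in place of a Lieb--Robinson bound.

\begin{prop}\label{prop:loc}
There is $\kappa>0$ such that the operator $[a(x),Pa(y)^\dagger]$ has norm at most $Ce^{-\kappa|x-y|}$ on $\cZ$.
\end{prop}

\begin{proof}
Choose $D$ and $p$ such that every $B\in\mathcal B$ involves only $a_0,\dots,a_D$ and removes at most $p$ particles, and such that $pD<d_p$. All monomials of degree $p$ in $a_0,\dots,a_D$ vanish on $\cZ$. We add them to $\mathcal B$. This increases $H$ and leaves $\cZ$ unchanged.

Translations act irreducibly on the center of mass of $p$ particles. So the projection onto finitely many of its oscillator states has the form $\int\chi(y)U_y\,dy$ with $\chi\in L^2$. Each added monomial $B$ is therefore an $L^2$ superposition of its translates, and $B^\dagger B\le CH$ by Cauchy--Schwarz. Summing over these monomials gives
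\[
\mathcal N(\mathcal N-1)\cdots(\mathcal N-p+1)\le CH,\qquad \mathcal N=\sum_{m\le D}a_m^\dagger a_m .
\]
Consequently, for every monomial $Q$ of degree less than $p$ in $a_0,\dots,a_D$, every $x$ and every $\eta>0$,
\begin{equation}\label{eq:rel}
Q(x)^\dagger Q(x)\le\eta H+C_\eta .
\end{equation}

Let $\bB\Phi$ be the family of functions $x\mapsto B(x)\Phi$ with $B\in\mathcal B$, so that $H=\bB^\dagger\bB$. Since annihilation operators have vanishing brackets,
\[
\bB H=(H+\bC)\bB .
\]
On the right, $H$ acts on the values of the functions, and $\bC$ is the integral operator with kernel $[B(x),B'(y)^\dagger]$. All these operators are bounded for a fixed particle number. By Wick's theorem the kernel is a finite sum of terms $c(x,y)Q'(y)^\dagger Q(x)$, where $Q$ and $Q'$ are as in \eqref{eq:rel} and $c(x,y)=O(e^{-|x-y|^2/4})$.

Let $\phi$ be a bounded real $1$-Lipschitz function on $\mathbb C$. By Cauchy--Schwarz and \eqref{eq:rel},
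\[
|\la W,e^\phi\bC e^{-\phi}W\ra|\le\la W,HW\ra+C_0\|W\|^2,
\]
with $C_0$ independent of $\phi$ and of the particle number. As $H$ commutes with $\phi$, this yields $\|e^\phi e^{-s(H+\bC)}e^{-\phi}\|\le e^{C_0s}$.

Take unit zero modes $\Phi,\Phi'$, and put $X=a(x)^\dagger\Phi'$ and $Y=a(y)^\dagger\Phi$. By Lemma \ref{lem:dens}(a), the vector $B(x')Y=[B(x'),a(y)^\dagger]\Phi$ has norm $O(e^{-|x'-y|^2/4})$, and similarly for $X$. With $\phi(x')=\min(|x'-y|,|x-y|)$ we obtain
\[
|\la X,He^{-sH}Y\ra|=|\la\bB X,e^{-s(H+\bC)}\bB Y\ra|\le Ce^{C_0s-|x-y|}.
\]
By the gap, the left side is also at most $e^{-\gamma s}\|\bB X\|\|\bB Y\|\le Ce^{-\gamma s}$. Integrating the smaller bound over $s>0$ gives $|\la X,(1-P)Y\ra|\le Ce^{-\kappa|x-y|}$. To conclude, note that
\[
\la\Phi',[a(x),Pa(y)^\dagger]\Phi\ra=[a(x),a(y)^\dagger]\,\la\Phi',\Phi\ra-\la X,(1-P)Y\ra .\qedhere
\]
\end{proof}

The following lemma is a form of the $k^4$ law of Girvin, MacDonald and Platzman \cite{GMP}.

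\begin{lem}\label{lem:leak}
If $g$ is smooth and bounded and $\Phi$ is a unit zero mode, then $\|(1-P)T_g\Phi\|\le C\|\nabla^2g\|_{L^2}$.
\end{lem}

\begin{proof}
We have
\[
B(x)T_g\Phi=\int g(y)\,[B(x),a(y)^\dagger]\,a(y)\Phi\,dy,
\]
and the integrand has norm at most $C|g(y)|e^{-|x-y|^2/4}$. The integral vanishes when $g$ is affine, because $T_1$, $T_x$ and $T_{\bar x}$ preserve the polynomial zero modes, which are dense in $\cZ_N$. We may therefore subtract from $g$ its Taylor polynomial of order one at $x$. This gives
\[
\|B(x)T_g\Phi\|\le C\int\!\!\int_0^1|y|^2e^{-|y|^2/4}\,|\nabla^2g(x+sy)|\,ds\,dy .
\]
By Minkowski's inequality, $\la T_g\Phi,HT_g\Phi\ra\le C\|\nabla^2g\|_{L^2}^2$. Now use the gap.
\end{proof}

\section{The edge fields}\label{sec:edge}

\subsection{Definitions and locality}
Let $k\mid N$ and $R=\sqrt{\sigma N}$. Put $R_*=R+\delta_0$, where $\delta_0$ is a large constant that will be chosen in Section \ref{sec:nonzero}. We define operators on $\cZ$ by
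\[
\hat e(\zeta)\Phi=R^h\zeta^{\Lambda_N}e^{-R_*^2/2}\,\Phi(R_*/\zeta,\cdot)=\sum_n\zeta^{-n-h}\hat e_n\Phi,\qquad\hat f_n=P\hat e_{-n}^\dagger,
\]
and $\hat f(\zeta)=\sum\hat f_n\zeta^{-n-h}$. From now on adjoints are taken in $\cZ$. Stirling's formula gives, for fixed $n$,
\begin{equation}\label{eq:stirling}
\hat e_n=(c_0+o(1))\,R^{h-1/2}\,a_{\Lambda_N+h+n},
\end{equation}
where $c_0>0$ does not depend on $n$.

We say that $\cZ_{N+q}$ has \emph{charge} $q$, and define the \emph{weight} on it by $L_0=\deg-d_N-q(\Lambda_N+h)$. Then $\hat e_n$ and $\hat f_n$ lower the weight by $n$, and have charges $-1$ and $1$. The lowest weight $h_q$ at charge $q$ is attained on a line. By \eqref{eq:d} it does not depend on $N$, and
\begin{equation}\label{eq:hq}
h_0=0,\qquad h_{\pm1}=h,\qquad h_{q+k}=h_q+Kq+kK/2 .
\end{equation}
In particular $\hat e(\zeta)\Omega_N$ and $\hat f(\zeta)\Omega_N$ contain no negative powers of $\zeta$.

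A \emph{monomial field} is a product $A(\zeta)=\partial^{\ell_1}\hat e(\zeta)\cdots\partial^{\ell_j}\hat e(\zeta)$, or the same product with $\hat f$. Its weight is $w=jh+\sum\ell_i$, and we write $A(\zeta)=\sum A_n\zeta^{-n-w}$. On the unit circle, $A(\zeta)^\dagger$ is a combination, with bounded coefficients, of monomial fields of the other kind and of weight at most $w$.

\begin{lem}\label{lem:mono}
Let $A$ and $A'$ be monomial fields of weights $w$ and $w'$. For $|\zeta|=|\zeta'|=1$,
\[
\|A(\zeta)\|\le CR^w,\qquad\|[A(\zeta),A'(\zeta')]\|\le CR^{w+w'}e^{-\kappa R|\zeta-\zeta'|}.
\]
\end{lem}

\begin{proof}
Within distance $1/R$ of the unit circle, $\hat e(\zeta)$ is $a(R_*/\zeta)$ times a scalar of modulus
\[
R^h|\zeta|^{\Lambda_N}e^{R_*^2(|\zeta|^{-2}-1)/2}\le CR^h,
\]
because $\Lambda_N-R_*^2=O(R)$. Also $\hat f(\zeta)=\zeta^{-2h}\hat e(1/\bar\zeta)^\dagger$. Express the derivatives by Cauchy's formula on circles of radius $1/R$. Then apply Lemma \ref{lem:dens}(a), Proposition \ref{prop:loc} and the Leibniz rule.
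\end{proof}

\subsection{The scaling limit}
Each field has norm up to $R^h$, so the next bound requires cancellations. They come from the minimality of the degrees.

\begin{prop}\label{prop:bdd}
For every word $\hat w$ in the $\hat e_n$ and $\hat f_n$, the norm $\|\hat w\Omega_N\|$ is bounded as $N\to\infty$.
\end{prop}

\begin{proof}
We first treat the vectors $\hat e_{-h-\ell_1}\cdots\hat e_{-h-\ell_j}\Omega_N$ and $\hat f_{-h-\ell_1}\cdots\hat f_{-h-\ell_j}\Omega_N$ with $\ell_i\ge0$. We fix $j$ and argue by induction on $\ell=\sum\ell_i$. Let $A$ be the corresponding monomial field, of weight $w=jh+\ell$, and put
\[
\Gamma(n)=\la\Omega_N,[A_n,A_n^\dagger]\Omega_N\ra=\|A_n^\dagger\Omega_N\|^2-\varepsilon^j\|A_n\Omega_N\|^2 .
\]
These numbers are the Fourier coefficients of $\la\Omega_N,[A(\zeta),A(1)^\dagger]\Omega_N\ra$. By Lemma \ref{lem:mono}, their finite differences of order $s$ are at most
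\[
CR^{2w}\int_{-\pi}^{\pi}|\theta|^se^{-cR|\theta|}\,d\theta\le CR^{2w-s-1}.
\]
In particular the differences of order $2w-1$ are bounded.

There are $2w-1$ indices $n$ with $|n|<w$. For each of them $A_n\Omega_N=0$. The vector $A_n^\dagger\Omega_N$ has weight $n<jh+\ell$, and is a fixed finite combination of vectors covered by the induction hypothesis. So $\Gamma$ is bounded at these indices, and hence also at $n=-w$. There $A_{-w}^\dagger\Omega_N=0$, and $A_{-w}\Omega_N$ is $\prod\ell_i!$ times the vector under consideration. This completes the induction.

Now let $X_1,\dots,X_p\in\{\hat e,\hat f\}$, and put
\[
W=\la\Omega_N,X_1(\zeta_1)\cdots X_p(\zeta_p)\Omega_N\ra,\qquad Q=\prod_{i<j}(\zeta_i-\zeta_j)^s,
\]
with $s>ph$. By Lemma \ref{lem:mono}, exchanging two neighboring fields changes $QW$ on the unit torus by a sign and by $O(R^{ph-s})$. Move all the $\hat f$ to the left. Up to $o(1)$, each coefficient of $QW$ becomes a finite combination of inner products of the vectors treated above, so it is bounded. By the bounds $L_0\ge h_q$, the series $W$ is a fixed monomial times a power series in the ratios $\zeta_{i+1}/\zeta_i$. In the same ring, $Q$ is a monomial times a unit. Hence every coefficient of $W$ is bounded, and $\|\hat w\Omega_N\|^2$ is such a coefficient.
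\end{proof}

\begin{prop}\label{prop:va}
Along any subsequence on which all the numbers $\la\Omega_N,\hat w\Omega_N\ra$ converge, their limits are the vacuum expectations of a unitary vertex superalgebra $V$, generated by fields $e$ and $f$ of weight $h$. This algebra is graded by charge. At charge $q$ its weights are at least $h_q$, and the space of weight $h_q$ has dimension at most one.
\end{prop}

\begin{proof}
The limits define a positive functional on the free algebra on the $e_n$ and $f_n$, with involution $e_n^*=f_{-n}$. Let $V$ be the quotient by the null vectors, and $\one$ the class of $1$. The statements on the gradings pass to the limit. Thus $e$ and $f$ are fields, regular on $\one$, and $[e,e]=[f,f]=0$.

Let $A$ be a monomial field in $e$, and $A'$ one in $f$ with the same number of factors. On a given word, each of their modes acts by a finite sum whose length does not depend on $N$. Before the limit, every coefficient of $(\zeta-\zeta')^{w+w'}[A(\zeta),A'(\zeta')]$ has norm $O(1/R)$, by Lemma \ref{lem:mono}. With Proposition \ref{prop:bdd}, this gives
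\begin{equation}\label{eq:local}
(\zeta-\zeta')^{w+w'}[A(\zeta),A'(\zeta')]=0\quad\text{in }V.
\end{equation}
In particular $e$ and $f$ are mutually local. Their vacuum expectations are therefore rational functions, with poles only where an $e$ meets an $f$.

We claim that these functions are translation invariant. The series $(\zeta'-\zeta)^{w+w'}\la A'(\zeta')A(\zeta)\ra$ is homogeneous of degree zero and has no negative powers of $\zeta$. By \eqref{eq:local} it has no negative powers of $\zeta'$. So it is constant, and $\la A'(\zeta')A(\zeta)\ra$ depends only on $\zeta'-\zeta$. Up to factorials, these are the Taylor coefficients of $\la f(y_1)\cdots f(y_j)e(x_1)\cdots e(x_j)\ra$ at the point where all $y_a=\zeta'$ and all $x_i=\zeta$. The claim follows.

For $m=0,\pm1$, define derivations of the free algebra by $\delta_mX_n=((h-1)m-n)X_{n+m}$, where $X=e,f$. They satisfy the relations of $\mathfrak{sl}_2$, and $\delta_m(w)^*=-\delta_{-m}(w^*)$. The claim says that our functional vanishes on the image of $\delta_{-1}$. It then vanishes on the image of $\delta_1$ as well. Hence the formula $L_m(w\one)=\delta_m(w)\one$ defines operators on $V$ with $L_m^\dagger=L_{-m}$. The existence theorem \cite[Theorem 4.5]{Kac} now makes $V$ a vertex superalgebra with translation operator $L_{-1}$.
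\end{proof}

At this point the limit could still be trivial, with $e=f=0$.

\section{Factorizations at the edge}\label{sec:fact}

\subsection{The norm of a quasihole}
Define $g_\ell$ by $\prod_i(1-tx_i)^K=\sum_\ell g_\ell t^\ell$. By \eqref{eq:cluster}, each $g_\ell\Psi_N$ is a zero mode. We need an upper bound for their norms with the sharp exponent.

\begin{prop}\label{prop:qh}
There is $\delta_1$ such that, for $k\mid N$ and $z=R+\delta$ with $\delta\ge\delta_1$,
\[
Q(z):=\sum_{\ell\le R}z^{-2\ell}\|g_\ell\Omega_N\|^2\le C(z/\delta)^{kK}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: test functions.} Let $\mathcal C$ be the cone $|\Im x|<\Re x-R-\delta/2$, which contains the ray $[z,\infty)$. Put $\omega(x)=\delta+|x-z|$. On $\mathcal C$ we have $|x|-R\ge\omega/4$. Cutting off inside $\mathcal C$, we obtain a smooth real function $G$ that equals $\arg(z-x)$ outside $\mathcal C$ and satisfies $|\nabla^jG|\le C_j\omega^{-j}$. With $\theta=\arg x$, set
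\[
u=\partial_\theta G,\qquad b=i(\bar\partial u\,\partial G-\partial u\,\bar\partial G).
\]
Then $|\nabla^ju|\le C_j(z+\omega)\omega^{-j-1}$ and $|\nabla^jb|\le C_j(z+\omega)\omega^{-j-3}$. Outside $\mathcal C$,
\[
u=-\Re\frac{x}{z-x},\qquad b=\frac{z\Re(z-x)}{2|z-x|^4}.
\]
For $t\le R+\delta/2$, the function $b$ is positive on the disc $|x|<t$. Expanding in powers of $x/z$ shows that its integral over this disc is $t^2/(2(z^2-t^2))$.

\emph{Step 2: a commutator estimate.} We show that every unit vector of $\cZ_N$ satisfies
\begin{equation}\label{eq:comm}
\la i[PT_uP,PT_GP]\ra\le\mu+\eta\la L_0\ra,\qquad\mu=\frac{\nu R^2}{2(z^2-R^2)}+Cz\delta^{-5/3},\quad\eta=\frac C\delta .
\end{equation}
By Lemma \ref{lem:leak}, removing the projections costs at most $C\|\nabla^2u\|_{L^2}\|\nabla^2G\|_{L^2}\le Cz\delta^{-3}$.

Let $\psi(x)=a(x)\Phi$. Let $\Pi$ be the one-particle projection onto the lowest Landau level, whose kernel has modulus $e^{-|x-y|^2/2}$, and put $\mathsf H_g=(1-\Pi)g\psi$. Then $\la[T_u,T_G]\ra=\la\mathsf H_G,\mathsf H_u\ra-\la\mathsf H_u,\mathsf H_G\ra$. For $g=u$ or $G$, Taylor's formula gives
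\[
\mathsf H_g(x)=\int(g(x)-g(y))\Pi(x,y)\psi(y)\,dy=-\bar\partial g(x)\,a_1(x)\Phi+\text{remainder}.
\]
Since $\psi$ is bounded and $\omega$ varies slowly, the remainder obeys the bound stated above for $\nabla^2g$. Moreover $\|a_1(x)\Phi\|^2=\rho+\partial\bar\partial\rho$, and $\nabla\rho$ is bounded. After an integration by parts we find
\[
\la i[T_u,T_G]\ra=\int b\rho\,dx+O\Big(\int(z+\omega)\omega^{-4}dx\Big)=\int b\rho\,dx+O(z\delta^{-2}).
\]

Put $s=\delta^{1/3}$, and let $b_1$ be the restriction of $b$ to the disc $|x|<R+s$. It is nonnegative. Its total variation is $O(z\delta^{-2})$, and its integral is $R^2/(2(z^2-R^2))+O(sz\delta^{-2})$. Convolving $b_1$ with the normalized Gaussian $\tau^{-1}e^{-|x|^2/\tau}$ changes it by $O(\sqrt\tau\,z\delta^{-2})$ in $L^1$. Lemma \ref{lem:dens}(a,b), with $\tau=\delta^{2/3}$, gives $\int b_1\rho\,dx\le\mu$. Outside the disc, Lemma \ref{lem:dens}(c) gives
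\[
\int_{|x|>R+s}|b|\rho\,dx\le C\frac z\delta e^{-cs^2}+\frac{C\la L_0\ra}{s}\int\frac{|b|}{|x|}dx\le Cz\delta^{-5/3}+\frac C\delta\la L_0\ra .
\]
This proves \eqref{eq:comm}.

\emph{Step 3: an energy inequality.} Let $\Phi\in\cZ_N$ be a polynomial of norm one, and let $\lambda(t)$ be the expectation of $L_0$ in $e^{itPT_GP}\Phi$. Rotation covariance gives $i[L_0,T_G]=T_u$, which is bounded. Hence $\lambda'(0)=\la T_u\ra$, and $\lambda''\le\mu+\eta\lambda$ by \eqref{eq:comm}. Since $\lambda\ge0$ on $\mathbb R$, it follows that
\begin{equation}\label{eq:sug}
\la T_u\ra^2\le2\mu\la L_0\ra+\eta\la L_0\ra^2 .
\end{equation}
Indeed, after reversing time we may assume $\lambda'(0)<0$. The quantity $\lambda'^2-2\mu\lambda-\eta\lambda^2$ is nondecreasing as long as $\lambda'<0$. If it were positive at $0$, then $\lambda'$ would stay below a negative constant forever, which is impossible.

\emph{Step 4: the quasihole.} Take $\Phi=Q(z)^{-1/2}\sum_{\ell\le R}z^{-\ell}g_\ell\Omega_N$, and put $\cL=\la L_0\ra=-zQ'(z)/(2Q(z))$. Newton's identity $\ell g_\ell=-K\sum_{n=1}^\ell p_ng_{\ell-n}$ gives
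\[
\cL=-K\Re\sum_{n\ge1}z^{-n}\la p_n\ra .
\]
We claim that
\begin{equation}\label{eq:LT}
\cL=K\la T_u\ra+O(ze^{-c\delta^2}).
\end{equation}
By Lemma \ref{lem:dens}(c), $\rho(x)\le Ce^{-(|x|-R-1)^2}$ for $|x|\ge R+1$. So replacing $u$ by $-\Re\frac x{z-x}$ on $\mathcal C$ causes an error of the stated size. We compare the two sides on each circle $|x|=t$. There $\rho=\sum_{|n|\le R}\rho_ne^{in\theta}$, and the circle contributes $\frac12\sum_{n\ne0}(t/z)^{|n|}\rho_n$ to $-\cL/K$. For $t<z$ this is exactly the mean of $\rho\Re\frac x{z-x}$.

For $t>z$, the mean of $|\Re\frac x{z-x}|$ is $1$. Also, the multiplier $|n|$ has norm at most $R$ on trigonometric polynomials of degree at most $R$ with the supremum norm. This is Bernstein's inequality for conjugate polynomials \cite[Chapter X, \S3]{Zyg}. So the multiplier $(t/z)^{|n|}$ has norm at most $(t/z)^R\le e^{t-z}$. Both contributions are thus $O(e^{t-z}e^{-(t-R-1)^2})$, and integrating over $t>z$ proves \eqref{eq:LT}.

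Since $K^2\nu=kK$, equations \eqref{eq:sug} and \eqref{eq:LT} give, for $\delta$ large,
\[
-\frac{zQ'(z)}{2Q(z)}=\cL\le\frac{kKR^2}{z^2-R^2}+Cz\delta^{-5/3}.
\]
Integrate from $z$ to infinity, where $Q=1$. The result is $Q(z)\le C\big(z^2/(z^2-R^2)\big)^{kK}\le C(z/\delta)^{kK}$.
\end{proof}

\subsection{The cluster field}\label{sec:nonzero}
Define the field $\hat E$ on $\cZ$ by
\[
\hat e(\zeta+t\xi_1)\cdots\hat e(\zeta+t\xi_k)=t^{d_k}\Psi_k(\xi)\,\hat E(\zeta)+O(t^{d_k+1}).
\]
It is a fixed combination of monomial fields of weight $w=kh+d_k=kK/2$. So it has a limit $E$ in every algebra $V$ given by Proposition \ref{prop:va}. Let $\cE$ be the local operator that annihilates the $k$-particle state $\Psi_k/\|\Psi_k\|^2$. On zero modes, $\cE(x)\Phi=e^{-k|x|^2/2}\Phi([x]_k,\cdot)$. For $|\zeta|=1$ it follows that
\[
\hat E(\zeta)=\pm R^{kh}R_*^{d_k}\,\zeta^{k\Lambda_N-2d_k}\,\cE(R_*/\zeta).
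\]
As $k\Lambda_N-2d_k=K(N-k)$, the factorization \eqref{eq:cluster} gives
\begin{equation}\label{eq:Emodes}
\hat E_{-w-\ell}\,\Omega_N=\lambda_N\,R_*^{-\ell}g_\ell\,\Omega_{N-k}\qquad(\ell\ge0)
\end{equation}
for a scalar $\lambda_N$.

\begin{prop}\label{prop:nonzero}
If $\delta_0$ is large enough, then $\liminf|\lambda_N|>0$. Hence $E_{-w}\one\neq0$ in every subsequential limit.
\end{prop}

\begin{proof}
Put
\[
\chi_N(t)=R^{-kK}\la\Omega_N,[\hat E(e^{it/R}),\hat E(1)^\dagger]\Omega_N\ra\qquad(|t|\le\pi R).
\]
By Lemma \ref{lem:mono}, $|\chi_N(t)|+|\chi_N'(t)|\le Ce^{-c|t|}$. We first show that $\chi_N(0)$ stays away from zero. We have
\[
\chi_N(0)=(R_*/R)^{2d_k}\Big(\la[\cE(R_*),\cE(R_*)^\dagger]\ra-\|(1-P)\cE(R_*)^\dagger\Omega_N\|^2\Big),
\]
where the bracket and the adjoints are now taken in the full Fock space.

By Lemma \ref{lem:dens}(c) and Cauchy's estimates, $\|a_m(x)\Omega_N\|\le C_me^{-c(|x|-R)^2}$ for $|x|\ge R$. Normal ordering then shows that the first term is $\|\Psi_k\|^{-2}+O(e^{-c\delta_0^2})$. For the second term, normal order $[B(x),\cE(R_*)^\dagger]$. The terms that contain no annihilation operator add up to zero, because $\Psi_k$ is a zero mode. Every other term has a coefficient $O(e^{-|x-R_*|^2/4})$ and ends with an annihilation operator at $x$. So the energy of $\cE(R_*)^\dagger\Omega_N$ is $O(e^{-c\delta_0^2})$, and by the gap so is the second term. We fix $\delta_0\ge\delta_1$ so large that $\chi_N(0)\ge\frac12\|\Psi_k\|^{-2}$.

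Every subsequence of the $\chi_N$ has a further subsequence that converges, pointwise and in $L^1$, to a nonzero continuous function $\chi$ with exponential decay. Its Fourier transform $\widehat\chi(y)=\int\chi(t)e^{-iyt}dt$ is real analytic and nonzero, so it does not vanish identically on $[0,\frac12]$. For $\ell\ge0$ we have $\hat E_{-w-\ell}^\dagger\Omega_N=0$, by \eqref{eq:hq}. Therefore
\[
R^{-kK}\sum_{\ell\le R/2}\|\hat E_{-w-\ell}\Omega_N\|^2=\frac1{2\pi R}\sum_{\ell\le R/2}|\widehat{\chi}_N(\ell/R)|\longrightarrow\frac1{2\pi}\int_0^{1/2}|\widehat\chi(y)|\,dy>0 .
\]
On the other hand, by \eqref{eq:Emodes} and Proposition \ref{prop:qh} for $N-k$ particles with $z=R_*$, the left side is at most $C|\lambda_N|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $V$ be any subsequential limit.

\emph{Normalization.} Since $E\one\ne0$, we have $e(\zeta)\one=e^{\zeta L_{-1}}e_{-h}\one\ne0$. The subsequence was arbitrary, so $\|\hat e_{-h}\Omega_N\|\asymp1$. By \eqref{eq:stirling}, $\alpha_N\asymp R^{1-2h}\asymp N^{(1-\cS)/2}$. We divide $e$ and $f$ by $\|e_{-h}\one\|$, which gives the normalization of (i). Then
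\begin{equation}\label{eq:two}
\la f(y)e(x)\ra=(y-x)^{-\cS},\qquad\la e(x)f(y)\ra=\varepsilon(-1)^{\cS}(x-y)^{-\cS}.
\end{equation}

\emph{Inserting a cluster.} Let $F$ be the field with modes $F_n=E_{-n}^\dagger$. Up to sign, it is the leading coefficient of a product of $k$ fields $f$, so it belongs to $V$. Let $X$ be one of $e,f,E,F$, and let $q$ be its charge. Its weight is $h_q$. The product $F(y)X(\zeta)$ contains only fields of weight at least $h_{q+k}$, so by \eqref{eq:hq} it is $O((y-\zeta)^{Kq})$. Likewise $h_{-k}=kK/2$ shows that a correlation function containing $F(y)$ is $O(y^{-kK})$ as $y\to\infty$. If $X_1,\dots,X_p$ are such fields, of total charge $-k$, Liouville's theorem gives
\begin{equation}\label{eq:insert}
\la F(y)X_1(\zeta_1)\cdots X_p(\zeta_p)\ra=\prod_i(y-\zeta_i)^{Kq_i}\cdot(\text{a function of the }\zeta_i).
\end{equation}

\emph{The ground states.} Let $n=jk$. By \eqref{eq:inv}, the vector $\hat e(x_1)\cdots\hat e(x_n)\Omega_N$ is a zero mode as a function of $x_1,\dots,x_n$. Its part of degree $d_n$ is therefore $\Psi_n(x)$ times a vector, and the same holds in $V$. Applying \eqref{eq:insert} to each $y_a$, we obtain
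\begin{equation}\label{eq:FFee}
\la F(y_1)\cdots F(y_j)e(x_1)\cdots e(x_n)\ra=b_j\,\Psi_n(x)\prod_{a<b}(y_a-y_b)^{kK}\prod_{a,i}(y_a-x_i)^{-K}.
\end{equation}
Indeed, the factor that depends only on $x$ has degree $d_n$ by homogeneity. Letting $y_1,\dots,y_j$ tend to infinity in turn shows that it is a matrix element of $e(x_1)\cdots e(x_n)\one$. Also $b_1\ne0$, because $\la F(y)E(x)\ra\ne0$.

\emph{The correlation functions.} The product $e(y+t\xi_1)\cdots e(y+t\xi_{k-1})F(y)$ has charge $1$. At this charge the lowest weight is $h$, and its space is spanned by $f_{-h}\one$. So the expansion in $t$ starts with $t^{d_{k-1}-(k-1)K}\phi(\xi)f(y)$ for a scalar function $\phi$. The polynomial $\Psi_k([y]_{k-1},x)$ is nonzero, because $\Psi_k$ has degree exactly $d_k-d_{k-1}$ in $x$. The case $j=1$ of \eqref{eq:FFee} then shows that $\phi$ is a nonzero multiple of $\Psi_{k-1}(\xi)\prod\xi_i^{-K}$.

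Perform this fusion at each $y_a$ in \eqref{eq:FFee}. The result is the formula in (iii), with $c_j$ a nonzero multiple of $b_j$. The space of charge and weight zero is $\mathbb C\one$, so $f(y)e(x)=(y-x)^{-\cS}(1+O(y-x))$. This gives the stated leading term of $G_j$. By induction $G_j\neq0$, so $b_j\neq0$, and (ii) and (iii) follow.

The $c_j$, and hence the $G_j$, do not depend on the subsequence. Every other correlation function of $e$ and $f$ is a reordering of some $G_j$, or vanishes by conservation of charge. So the whole sequence converges, which proves (i).

\emph{The current.} Define $J$ by
\[
F(y)E(x)=\|E_{-w}\one\|^2(y-x)^{-kK}\big(1+K(y-x)J(x)+\cdots\big).
\]
By \eqref{eq:insert},
\[
\Big\la F(y)E(x)\prod_iX_i(\zeta_i)\Big\ra=\la F(y)E(x)\ra\prod_i\Big(\frac{y-\zeta_i}{x-\zeta_i}\Big)^{Kq_i}\Big\la\prod_iX_i(\zeta_i)\Big\ra .
\]
Expanding at $y=x$, we get
\begin{equation}\label{eq:ward}
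\Big\la J(x)\prod_iX_i(\zeta_i)\Big\ra=\sum_i\frac{q_i}{x-\zeta_i}\Big\la\prod_iX_i(\zeta_i)\Big\ra .
\end{equation}
This gives the brackets of $J_n$ with $e$ and $f$, and shows that $J_0$ is the charge. Taking $X_1=F$ and $X_2=E$ gives $\la J(x)J(x')\ra=\nu(x-x')^{-2}$, and hence the Heisenberg relations. For $n>0$, the operator $J_n-J_{-n}^\dagger$ commutes with all modes of $e$ and $f$ and kills $\one$, so it is zero. This proves (iv).\qed

\section{Applications}\label{sec:app}

\subsection{The shift and the filling factor}
\begin{cor}\label{cor:shift}
Let $H$ be clustered and gapped.
\begin{enumerate}[(a)]
\item The shift is even for bosons and odd for fermions.
\item We have $\nu\cS\ge1$. If equality holds, then $\Psi_n$ is proportional to the Laughlin polynomial $\prod_{i<j}(x_i-x_j)^{1/\nu}$ for $k\mid n$.
\item For fixed $\ell\ge0$, we have $\|a_{\Lambda_N-\ell}\Omega_N\|^2/\alpha_N\to\binom{\ell+\cS-1}{\ell}$.
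\end{enumerate}
\end{cor}

\begin{proof}
The constant $\varepsilon(-1)^{\cS}$ in \eqref{eq:two} is $\|f_{-h}\one\|^2$, which proves (a). Expanding the first function in \eqref{eq:two} gives (c).

For (b), let $v=e_{-h}\one$. Then $\|L_{-1}v\|^2=\cS$, $\|J_{-1}v\|^2=\nu$ and $\la J_{-1}v,L_{-1}v\ra=-1$, so Cauchy--Schwarz gives $\nu\cS\ge1$. In case of equality, $L_{-1}v=-\sigma J_{-1}v$. By \eqref{eq:FFee} and \eqref{eq:ward}, this means that $\partial_i\Psi_n=\sigma\sum_{j\ne i}\Psi_n/(x_i-x_j)$.
\end{proof}

For instance, no gapped clustered Hamiltonian for fermions has the quantum numbers $(\nu,\cS)=(2/5,4)$ of Jain's state, or the quantum numbers $(1/2,1)$ of the particle--hole symmetric Pfaffian. For shift $2$ the ground states can be classified completely.

\begin{cor}
If $H$ is clustered and gapped and $\cS=2$, then there is an integer $k'\ge1$ such that, for $k\mid n$, the polynomial $\Psi_n$ is the bosonic Read--Rezayi state of level $k'$. That is, it is the symmetric polynomial of lowest degree that vanishes when $k'+1$ variables coincide.
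\end{cor}

\begin{proof}
The particles are bosons, and $e$ and $f$ have weight one. Put $t=e_0f_{-1}\one$. It is nonzero, because $\la J_{-1}\one,t\ra=-1$. The zero mode of its field is $[e_0,f_0]$. This operator acts by scalars on the lines spanned by $e_{-1}\one$ and $f_{-1}\one$, and $\la f_{-1}\one,[e_0,f_0]f_{-1}\one\ra=-\|t\|^2\ne0$. So the three fields generate the affine algebra $\widehat{\mathfrak{sl}}_2$. Being unitary, $V$ is its integrable vacuum module of some level $k'\ge1$.

By the theorem of Feigin and Stoyanovsky \cite{FS} (see also \cite[\S1]{FJMM}), the matrix elements of $e(x_1)\cdots e(x_n)\one$ are exactly the symmetric polynomials that vanish when $k'+1$ variables coincide. We saw in the proof of Theorem \ref{main} that those of lowest degree are the multiples of $\Psi_n$.
\end{proof}

\subsection{Jack polynomials}\label{sec:jack}
Let $k\ge1$ and $r\ge2$, with $k+1$ and $r-1$ coprime, and put $\beta=-(r-1)/(k+1)$. Let $P_\lambda$ be the monic Jack polynomial with parameter $1/\beta$ \cite{Macd}. A partition with $N$ parts, zeros included, is \emph{admissible} if $\lambda_i-\lambda_{i+k}\ge r$ for all $i\le N-k$. By \cite[\S\S2--3]{FJMM}, the admissible $P_\lambda$ are well defined. Their span $I_N$ is an ideal of symmetric polynomials, stable under $\sum\partial_i$, and the coefficients of its elements in one variable lie in $I_{N-1}$.

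Fix $M\ge0$ and let $\Delta$ be the Vandermonde determinant. The spaces $\Delta^MI_N$ are the polynomial zero modes of a local Hamiltonian with $\varepsilon=(-1)^M$. To see this, note that the number of non-admissible partitions with $k+1$ parts and a given size is bounded. So $I_{k+1}$ contains all translation invariant symmetric polynomials of degree greater than some $D$. We penalize the relative degrees less than $M$ in each pair. In each $(k+1)$-tuple, we penalize the relative states of degree at most $D+M\binom{k+1}2$ that are orthogonal to $\Delta^MI_{k+1}$.

The elements of $\Delta^MI_N$ are then zero modes. Conversely, a polynomial zero mode is $\Delta^M$ times a symmetric polynomial, and it lies in $\Delta^MI_{k+1}$ as a function of any $k+1$ variables. Taking suitable coefficients in the other variables shows that the lexicographically leading exponent of the quotient by $\Delta^M$ is admissible. Subtracting multiples of the $\Delta^MP_\lambda$ proves the claim.

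The ground state is $\Psi_N=\pm\Delta^MP_\lambda$ with $\lambda_i=r\lfloor(N-i)/k\rfloor$. Setting $k$ variables equal to zero shows that any Hamiltonian with these zero modes is clustered, with
\[
K=r+kM,\qquad\cS=r+M .
\]
The case $k=1$ gives the Laughlin states, $r=2$ the Read--Rezayi states, and $(k,r)=(2,3)$ the Gaffnian \cite{SRCB}.

\begin{cor}\label{cor:laughlin}
For the fermionic Laughlin state $\Psi_N=\Delta^3$, the conclusions of Theorem \ref{main} hold with
\[
G_j=\pm\frac{\Delta(x)^3\Delta(y)^3}{\prod_{a,i}(y_a-x_i)^3}.
\]
In particular $\alpha_N\asymp N^{-1}$, and the occupation numbers of the last orbitals are asymptotically in the ratio $1:3:6:10:\cdots$, as predicted by Wen \cite{Wen}.
\end{cor}

\begin{proof}
Let $H_Q$ be the pseudopotential $V_1$ on the sphere with flux $Q$. It is proved in \cite{OpenAI} that $H_Q^2\ge\frac1{25}H_Q$ on the whole Fock space for all large $Q$. A computer-assisted proof with constant $1/100$ is given in \cite{SK}. Rescale the stereographic coordinate by $\sqrt Q$. For a fixed particle number and degree, $H_Q$ then converges to the planar pseudopotential, and the inequality passes to the limit. So this Hamiltonian is gapped, and it is clustered with $k=1$ and $K=3$.
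\end{proof}

In the other direction, formula (iii) turns unitarity into a test on the single polynomial $\Psi_{k+1}$. For Jack polynomials the test gives the answer expected from \cite{Read} and from the numerical work \cite{JML,ERB}.

\begin{cor}
Let $H$ be clustered and gapped, and expand
\[
(1-x)^{-\sigma}x^{\cS-K}\,\Psi_{k+1}([0]_{k-1},1,x)=\mathrm{const}\cdot(1+s_1x+s_2x^2+\cdots).
\]
Then $s_1\le0$, and if $s_1=0$ then $s_2\ge0$. For the spaces $\Delta^MI_N$, this forces $k=1$ or $r=2$.
\end{cor}

\begin{proof}
By (iv) and Corollary \ref{cor:shift}(a), we can write
\begin{align*}
x^{\cS}e(x)f_{-h}\one&=\exp\Big(-\sigma\sum_{n\ge1}\frac{J_{-n}x^n}n\Big)(\one+xu_1+x^2u_2+\cdots),\\
x^{\cS}f(x)e_{-h}\one&=\exp\Big(\sigma\sum_{n\ge1}\frac{J_{-n}x^n}n\Big)(\one+xu'_1+x^2u'_2+\cdots),
\end{align*}
where the $u_\ell$ and $u'_\ell$ are killed by all $J_n$ with $n\ge0$. By skew-symmetry, the second series is obtained from the first by changing $x$ to $-x$ and applying $e^{xL_{-1}}$. Hence $u'_1=-u_1$. The operator $L_{-1}$ preserves the Heisenberg module generated by $\one$, which is orthogonal to $u_2$ and $u_2'$. So $u'_2=u_2$ when $u_1=0$.

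The inner product of the second series at $1$ with the first series at $x$ is $(1-x)^\sigma(1+\sum_\ell\la u'_\ell,u_\ell\ra x^\ell)$. It is also $x^{\cS}$ times the leading coefficient of $G_2$ as $y_1\to\infty$, evaluated at $y_2=0$, $x_1=1$ and $x_2=x$. In formula (iii), the corresponding coefficient of $\Psi_{2k}([y_1]_{k-1},\cdot)$ is a zero mode in $k+1$ variables. By homogeneity it has degree $d_{k+1}$, so it is a multiple of $\Psi_{k+1}$. Therefore $s_\ell=\la u'_\ell,u_\ell\ra$, which proves the inequalities.

For $\Delta^MI_N$, the series is $(1-x)^{-r/k}P_{(r)}(1,x)$, where $P_{(r)}(1,x)={}_2F_1(-r,\beta;1-r-\beta;x)$. Since $1-r-\beta=k\beta$, we find
\[
s_1=0,\qquad s_2=-\frac{r(k-1)(k+r)}{2k^2\,(k(r-2)-1)}\qquad(k\geq2).
\]
This is negative for $k\ge2$ and $r\ge3$.
\end{proof}

\section{Conclusion and perspective}\label{sec:conc}
For clustered Hamiltonians, the spectral gap alone implies the bulk--edge correspondence. The factorization of $\Psi_N$ at a cluster enters twice: it provides the lower bound that keeps the edge fields from vanishing, and it determines their correlation functions. The factorization formulas studied in \cite{BH,BGS,CDL} thus carry precise analytic information whenever a gap is present.

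Several questions remain. We have not proved that any Hamiltonian is gapped, and the Moore--Read and Read--Rezayi cases of that problem are still open. We have not shown in general that $V$ has a conformal vector, that it is rational, or that it accounts for every zero mode of bounded excess degree. It would also be desirable to remove the clustering hypothesis. The arguments of Section \ref{sec:edge} use it only through the degrees $d_N$, so the main difficulty is to prove Proposition \ref{prop:nonzero} without an explicit factorization.

\end{document}
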